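\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}
\hypersetup{breaklinks=true}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Blowdown and classification of convex ancient flows]{The blowdown and classification of convex ancient mean curvature flows}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine the blowdowns of convex ancient mean curvature flows in $\R^{n+1}$ without any noncollapsing assumption. To do so, we classify the collapsed flows in all dimensions: the convex ancient flows that sweep out a given slab are in one-to-one correspondence with the nonzero finite measures on $S^{n-1}$. The blowdown of any time slice is the polar cone of the support of the measure. Together with the work of Bamler-Lai in the noncollapsed case, this completes the classification of convex ancient flows. As applications, we classify the convex translators in slabs, prove that every collapsed flow is reflection symmetric, and show that every convex body circumscribing the unit sphere occurs as a squash-down.
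\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Convex ancient solutions of the mean curvature flow come in two kinds. Here, a \emph{convex ancient flow} is a smooth nonstatic mean curvature flow $M_t=\partial K_t\subset\R^{n+1}$, $t\in(-\infty,T)$, where the sets $K_t$ are closed and convex with nonempty interior. We always continue the flow as long as possible, so that $T\le\infty$ and $\bigcap_{t<T}K_t$ has empty interior. By the work of Wang \cite{Wang}, Brendle-Naff \cite{BN} and Bourni-Langford-Lynch \cite[Theorems 1.2 and 1.3]{BLL}, either $\bigcup_t K_t=\R^{n+1}$ and the flow is \emph{noncollapsed}, meaning that the inscribed radius is bounded below by a multiple of $1/H$, or $\bigcup_t K_t$ is an open slab and the flow is \emph{collapsed}. We are interested in the shape of the time slices at spatial infinity.

\begin{definition}[blowdown]
The \emph{blowdown} of the time slice $K_{t_0}$ is the closed convex cone $\check K_{t_0}:=\lim_{\lambda\to0}\lambda K_{t_0}$.
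\end{definition}

Extending a theorem of Choi-Haslhofer-Hershkovits \cite{CHH_wing}, Du-Haslhofer \cite{DH} proved that $\dim\check K_{t_0}\le n-2$ if $n\ge3$ and the flow is noncollapsed and does not split off a line. The noncollapsed case has since been settled completely. After the classification results in \cite{ADS,BC,CH}, Bamler-Lai \cite{BL1,BL2} showed that every noncollapsed flow is, up to a Euclidean factor, a round shrinking sphere, an ancient oval, a bowl, or one of the oval-bowls from \cite{HIMW}; see also \cite{CDZ,CH2}. Their description of the asymptotics, combined with \cite[Theorem 5.2]{DH}, improves the dimension bound to $\dim\check K_{t_0}\le1$.

It thus remains to remove the noncollapsing assumption. For $n=1$ the only collapsed flows are the grim reaper and the Angenent oval \cite{DHS,BLT_curves}. For $n\ge2$, uniqueness theorems are known for the rotationally symmetric ancient pancake \cite{BLT_pancake} and for translators in $\R^3$ \cite{HIMW}; see also \cite{SX,BLT_translators}. The work closest to ours is that of Bourni-Langford-Tinaglia \cite{BLT_polytopes}. They constructed collapsed flows out of regular polytopes, simplices and certain truncated cones, including examples with $n$-dimensional blowdown, and they obtained structure results for general flows in slabs. Here, we classify all collapsed flows.

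To state the result, we write points of $\R^{n+1}$ as $X=(x,y)\in\R^n\times\R$. After a rigid motion and a parabolic rescaling, a collapsed flow sweeps out the slab
\begin{equation}
\Sigma:=\R^n\times(-\tfrac\pi2,\tfrac\pi2).
\end{equation}
We identify the flow with its negative arrival time $w:\Sigma\to\R$, so that $K_t=\{w\le -t\}$. For example, the grim hyperplanes are given by $w=x\cdot z+G(y)+c$, where $z\in S^{n-1}$ and
\begin{equation}
G(y):=-\log\cos y.
\end{equation}
For $r>0$ we consider the measure on $S^{n-1}$ defined by
\begin{equation}\label{def_mur}
\mu_r(w):=\Big(\frac{r}{4\pi}\Big)^{\frac{n-1}{2}}\exp\Big(\frac{w(r\omega,0)-r}{2}\Big)\,d\omega,
\end{equation}
where $d\omega$ is the surface measure (the counting measure if $n=1$). We denote by $\mathfrak M$ the space of nonzero finite positive Borel measures on $S^{n-1}$, with the weak topology.

\begin{theorem}[classification of collapsed flows]\label{thm_class}
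Let $n\ge1$. For every convex ancient flow $w$ that sweeps out $\Sigma$, the limit $\mu(w):=\lim_{r\to\infty}\mu_r(w)$ exists in $\mathfrak M$. The map $w\mapsto\mu(w)$ is a bijection from the set of all such flows onto $\mathfrak M$, and it is a homeomorphism with respect to locally uniform convergence of $w$. Moreover:
\begin{enumerate}[(a)]
\item $w_1\le w_2$ if and only if $\mu(w_1)\le\mu(w_2)$.
\item For $\xi\in\R^n$ and $c\in\R$, the measure of the translated flow $w(x+\xi,y)+c$ is $e^{(\xi\cdot z+c)/2}\,d\mu(z)$, where $\mu=\mu(w)$.
\item There is a constant $C=C(n)$ such that, with $\mu=\mu(w)$,
\begin{equation}\label{eq_formula}
\Big|\,w(x,0)-2\log\int_{S^{n-1}}e^{x\cdot z/2}\,d\mu(z)\Big|\le C\qquad\textrm{for all }x\in\R^n.
\end{equation}
\end{enumerate}
\end{theorem}

We call $\mu(w)$ the \emph{asymptotic measure}, and write $M^\mu_t=\partial K^\mu_t$ for the flow with asymptotic measure $\mu$. No symmetry, compactness or curvature bound is assumed. Point masses correspond to the grim hyperplanes, and the uniform measure corresponds to the ancient pancake. In the latter case \eqref{eq_formula} gives the radius $|t|+(n-1)\log|t|+O(1)$, in agreement with \cite{BLT_pancake}. For the blowdown we obtain:

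\begin{theorem}[blowdown of convex ancient flows]\label{thm_blowdown}
The blowdown of any time slice of $M^\mu_t$ is
\begin{equation}\label{eq_polar}
\check K^\mu=\{(\xi,0)\,:\,\xi\cdot z\le0\textrm{ for all }z\in\spt\mu\}.
\end{equation}
A closed convex cone in $\R^{n+1}$ is the blowdown of a convex ancient flow that does not split off a line if and only if it contains no line and has dimension at most $n$.
\end{theorem}

In combination with the theorem of Bamler-Lai, Theorem \ref{thm_class} yields a complete list of solutions.

\begin{corollary}[classification of convex ancient flows]
Up to rigid motions, time translations and parabolic rescalings, every convex ancient flow in $\R^{n+1}$ is
\begin{itemize}
\item either a round shrinking sphere, an ancient oval, a bowl or an oval-bowl, possibly times a Euclidean factor,
\item or one of the flows $M_t^\mu$, where $\mu\in\mathfrak M$.
\end{itemize}
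\end{corollary}

Indeed, if the flow is noncollapsed, then its tangent flow at $-\infty$ is a multiplicity one sphere or cylinder \cite{HK,CM}, and \cite[Theorem 1.2]{BL2} gives the first alternative. This is the only place where we use \cite{BL1,BL2}.

\begin{corollary}[symmetries]\label{cor_sym}
Every collapsed convex ancient flow is symmetric under reflection across the midplane of its slab. The flow $M^\mu_t$ is invariant under an element of $\mathrm{O}(n)$ if and only if $\mu$ is.
\end{corollary}

This holds since $w(x,y)$ and $w(x,-y)$ have the same asymptotic measure, and since \eqref{def_mur} is $\mathrm O(n)$-equivariant. The reflection symmetry was proved for $n=2$ in \cite{BLT_polytopes}.

\begin{corollary}[classification of translators in slabs]
The flow $M_t^\mu$ translates with velocity $(v,0)$ if and only if $\spt\mu\subseteq\{z: v\cdot z=-1\}$. In particular, for $n\geq 2$ and $|v|>1$ the convex translators with velocity $(v,0)$ that sweep out $\Sigma$ are parametrized by the nonzero finite measures on an $(n-2)$-sphere.
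\end{corollary}

To see this, apply part (b) to the identity $w(x+tv,y)+t=w(x,y)$, which characterizes translators. For $n=2$ we recover the tilted grim planes and the $\Delta$-wings of \cite{HIMW}. For $n\ge3$ the family is infinite dimensional.

Finally, Bourni-Langford-Tinaglia \cite{BLT_polytopes} introduced the \emph{squash-down} $\lim_{t\to-\infty}|t|^{-1}K_t$. They showed that it circumscribes $S^{n-1}$, i.e. that it is an intersection of halfspaces of $\R^n$ which support $S^{n-1}$. We obtain the converse, and decide when the squash-down determines the flow.

\begin{corollary}[squash-downs]
The squash-down of $M_t^\mu$ is the set
\begin{equation}
\{(x,0)\,:\, x\cdot z\le1\textrm{ for all }z\in\spt\mu\}.
\end{equation}
Hence, every convex body circumscribing $S^{n-1}$ is a squash-down. It determines the flow up to space-time translations if and only if the points where its boundary touches $S^{n-1}$ are affinely independent.
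\end{corollary}

Here, the formula holds because $w(x,y)\ge w(x,0)$ by convexity and Corollary \ref{cor_sym}, and because $\lambda^{-1}w(\lambda x,0)\to\max_{z\in\spt\mu}x\cdot z$ as $\lambda\to\infty$ by \eqref{eq_formula}. The set of touching points is $\spt\mu$. It is affinely independent precisely if every continuous function on it is affine. By (b), this happens precisely if all measures with this support give translates of one flow.

\medskip

Let us explain the heuristic behind \eqref{eq_formula}. For very negative times the edge of the flow moves in $\R^n$ with speed roughly $1+H$. To leading order this gives the equation $2\Delta\phi+|\nabla\phi|^2=1$ for $\phi=w(\cdot,0)$. The Hopf-Cole transform $F=e^{\phi/2}$ turns this into $\Delta F=F/4$, whose positive solutions are the integrals in \eqref{eq_formula}. The use of this transform for forced mean curvature motion is due to Monneau-Roquejoffre-Roussier-Michon \cite{MRR}, who built subsolutions and travelling graphs from such integrals. Measures also parametrize the entire solutions of the Fisher-KPP equation constructed by Hamel-Nadirashvili \cite{HN}. Our main task is to extract a measure from an arbitrary flow, and to show that it determines the flow. We proceed as follows.

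In Section \ref{sec_basic}, we recast the problem in terms of convex solutions of the level set equation.

In Section \ref{sec_barriers}, we construct outer and inner barriers. They give a priori estimates, which show that the space of flows is compact modulo time translations.

In Section \ref{sec_setup}, we study the region where $|x|-w(x,0)=O(\log|x|)$, which carries almost all the mass of $\mu_r$. Using convexity, we show that in this region $w$ approaches a grim hyperplane at a polynomial rate.

In Section \ref{sec_measure}, we prove our key estimate, an approximate conservation law for $\mu_r$. It implies that $\mu_r$ converges at the rate $r^{-1/20}$, uniformly over all flows with $w(0)=0$. Applying this to all translates of $w$ gives \eqref{eq_formula}.

In Section \ref{sec_comparison}, we prove that ordered measures give ordered flows, by a version of the sliding method \cite{BerNir}.

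In Section \ref{sec_conclusion}, we construct flows for a dense set of finitely supported measures, and conclude by compactness.

\bigskip

\section{Basic properties of convex ancient flows}\label{sec_basic}

From now on, $C$ denotes positive constants that depend only on $n$. We write $D$ and $\Delta$ for the gradient and Laplacian in $\R^{n+1}$, while $\nabla$, $\Div$ and $\Delta_x$ act in the $x$-variables only.

A convex ancient flow has $H>0$ by the strong maximum principle. Our maximality convention is no restriction, since a convex flow can be continued until it loses its interior, by compact approximation and the interior estimates from \cite[Proposition 2.1]{BLL}. The negative arrival time $w$ is convex \cite[Proposition 3.2]{BLL}, and along the hypersurfaces $M_t$ it satisfies $H=1/|Dw|$, that is
\begin{equation}\label{eq_level}
\mathcal Q[w]:=\Delta w-\frac{D^2w(Dw,Dw)}{|Dw|^2}=1 .
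\end{equation}

We understand \eqref{eq_level} in the viscosity sense of \cite{ES1,CGG}. Namely, a $C^2$-function $W$ is a \emph{strict supersolution} if $\Delta W-D^2W(\nu,\nu)<1$, where $\nu=DW/|DW|$ at regular points, and $\nu$ is any vector with $|\nu|\le1$ at critical points. \emph{Strict subsolutions} are defined by the opposite strict inequality. A continuous function $w$ is a \emph{solution} if, on any open set, $w-W$ has no local maximum when $W$ is a strict supersolution, and no local minimum when $W$ is a strict subsolution. Setting $Z(w):=\{w=\inf w\}$, which may be empty, we have the following standard facts.

\begin{enumerate}[(V1)]
\item Locally uniform limits of solutions are solutions \cite{ES1,CGG}.
\item If $w_1,w_2\in C(\overline U)$ are solutions in a bounded open set $U$, then $\max_{\overline U}(w_1-w_2)=\max_{\partial U}(w_1-w_2)$. (Add a constant so that $w_1\le w_2$ on $\partial U$, and apply the comparison principle for the level set flow from \cite{CGG} to $\max\{w_i+t,0\}$.)
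\item A convex solution $w$ is smooth with $Dw\ne0$ outside $Z(w)$, and there its level sets $\{w=-t\}$ move by mean curvature. This is the interior regularity of level sets that are locally graphical \cite{ES3}.
\item The boundary of a smooth compact uniformly convex body shrinks to a point \cite{Huisken,GH}. If $\tau$ denotes the arrival time, with $\tau=0$ on the boundary, then $-\tau$ is a solution and $\sqrt\tau$ is concave \cite[Section 7]{ES1}.
\end{enumerate}

\begin{definition}[space of flows]
We denote by $\cA$ the set of convex solutions $w:\Sigma\to\R$ such that $w(X)\to\infty$ whenever $X$ tends to a point of $\partial\Sigma$. We equip $\cA$ with the topology of locally uniform convergence, and set $\cA_0:=\{w\in\cA: w(0)=0\}$.
\end{definition}

\begin{lemma}[arrival times]\label{lem_arrival}
The set $\cA$ consists exactly of the negative arrival times of the convex ancient flows that sweep out $\Sigma$.
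\end{lemma}

\begin{proof}
If $w\in\cA$, then the sets $K_t=\{w\le-t\}$, for $t<-\inf w$, are closed in $\R^{n+1}$ and bound a smooth flow by (V3). Since constants are not solutions, $Z(w)$ has empty interior.

Conversely, the negative arrival time $w$ of a flow is convex, tends to infinity at $\partial\Sigma$, and solves \eqref{eq_level} classically outside $Z=Z(w)$. It remains to consider points $X\in Z$. We can assume that $w(X)=0$.

Suppose $w-W$ has a local maximum at $X$, where $W$ is a strict supersolution. Then $W$ has a local minimum at $X$, so we can assume that $W$ is a positive definite quadratic form centered at $X$ and that the maximum is strict. For small $Y$, the function $w-W(\cdot-Y)$ has a local maximum near $X$. This point must lie in $Z$, so it is a local minimum of $W(\cdot-Y)$ and equals $X+Y$. Hence $Z$ has interior points, a contradiction.

Suppose $w-W$ has a local minimum at $X$, which we can assume is strict, where $W$ is a strict subsolution. For small $\sigma>0$, the function $\max\{w,\sigma\}-W$ has a local minimum near $X$, necessarily on the hypersurface $\{w=\sigma\}$. At this point $DW=\lambda Dw$ with $0\le\lambda\le1$, and the restriction of $W$ to the hypersurface has a local maximum. For $\nu=Dw/|Dw|$ this gives $\Delta W-D^2W(\nu,\nu)\le\lambda H|Dw|\le1$, again a contradiction.
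\end{proof}

\bigskip

\section{Barriers and compactness}\label{sec_barriers}

Our outer barriers are pieces of stretched grim hyperplanes. The slope bound in the next lemma was obtained, for flows with bounded curvature, in \cite[Section 2]{BLT_polytopes}.

\begin{lemma}[outer barriers]\label{lem_outer}
Suppose $w\in\cA$ satisfies $w\ge p\cdot x+c$ on $\Sigma$, where $0\neq p\in\R^n$ and $c\in\R$. Then $|p|\le1$. Moreover, for $0<\lambda<|p|$ and $|y|\ge(1-\lambda)\frac\pi2$ we have
\begin{equation}\label{eq_outer}
w(x,y)\ge p\cdot x+c+\lambda|p|\,G\Big(\frac{|y|-(1-\lambda)\frac\pi2}{\lambda}\Big).
\end{equation}
\end{lemma}

\begin{proof}
For $0<\lambda<|p|$, the function $W=p\cdot x+\lambda|p|G((y-y_0)/\lambda)$ satisfies $\mathcal Q[W]=|p|/\lambda>1$ and $|DW|\ge|p|$. Hence, if $y$ is restricted to a compact subinterval of $\{|y-y_0|<\lambda\pi/2\}$, then $W_\sigma=W-\sigma\sqrt{1+|x|^2}$ is a strict subsolution for all small $\sigma>0$. Note also that $w-W_\sigma\to\infty$ as $|x|\to\infty$ and at $\partial\Sigma$.

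If $|p|>1$, we take $y_0=0$ and $\lambda>1$. Then $w-W_\sigma$ has a minimum in $\Sigma$, which is impossible. Thus $|p|\le1$. Now take $(1-\lambda)\frac\pi2<y_0<\frac\pi2$. The minimum of $w-W_\sigma$ over $\{y_0\le y<\frac\pi2\}$ is attained on $\{y=y_0\}$, so it is at least $c$. Letting $\sigma\to0$ and then $y_0\to(1-\lambda)\frac\pi2$ gives \eqref{eq_outer} for $y>0$. The case $y<0$ follows by considering $w(x,-y)$.
\end{proof}

For the inner barriers we use a slowly varying profile, in the spirit of the supersolutions for pyramidal fronts in \cite{Taniguchi}.

\begin{lemma}[inner barriers]\label{lem_inner}
There is a constant $\beta=\beta(n)>0$ with the following property. Let $\alpha\in\mathfrak M$ be a measure that is not a point mass, and set
\begin{equation}
\psi(x):=\frac1\beta\log\int e^{\beta x\cdot z}\,d\alpha(z),\qquad \delta:=1-|\nabla\psi|^2 .
\end{equation}
Then $W^\alpha:=\psi+G+\frac{\delta}{24}\cos^2y$ is a strict supersolution in $\Sigma$.
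\end{lemma}

\begin{proof}
The quantities $\nabla\psi$, $\beta^{-1}\nabla^2\psi$ and $\beta^{-2}\nabla^3\psi$ are the mean, the covariance and the third central moment of the probability measure proportional to $e^{\beta x\cdot z}d\alpha$. Since $|z|=1$, the trace of the covariance is $\delta$. Thus $0<\delta\le1$, and for $\beta\le1$ we have $|\nabla^2\psi|+|\nabla\delta|+|\nabla^2\delta|\le C\beta\delta$. For small $\beta$, the function $W=W^\alpha$ therefore satisfies $|\nabla W|^2\le1-\frac\delta2$ and
\begin{equation}\label{eq_inner1}
\Delta W-D^2W(\nu,\nu)\le(1-\nu_{n+1}^2)W_{yy}+C\beta\delta\qquad\textrm{for }|\nu|\le1.
\end{equation}
Abbreviating $\mathsf c=\cos^2y$ and $\mathsf s=\sin^2y$, we have
\begin{equation*}
W_y=\big(1-\tfrac{\delta}{12}\mathsf c\big)\tan y,\qquad W_{yy}=\mathsf c^{-1}-\tfrac\delta{12}(\mathsf c-\mathsf s)>0 .
\end{equation*}
If $y=0$, then $W_{yy}=1-\frac\delta{12}$. If $y\ne0$, then $DW\ne0$, and for $\nu=DW/|DW|$ we get
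\begin{equation*}
(1-\nu_{n+1}^2)W_{yy}=\frac{|\nabla W|^2\,W_{yy}}{|\nabla W|^2+W_y^2}\le\frac{(1-\frac\delta2)\big(1-\frac{\delta}{12}\mathsf c(\mathsf c-\mathsf s)\big)}{(1-\frac\delta2)\mathsf c+\mathsf s(1-\frac\delta{12}\mathsf c)^2}.
\end{equation*}
The last denominator is at most $1$, and it exceeds the numerator by at least
\begin{equation*}
\tfrac\delta2\mathsf s-\tfrac\delta6\mathsf c\mathsf s+(1-\tfrac\delta2)\tfrac\delta{12}(\mathsf c^2-\mathsf c\mathsf s)\ge\delta\big(\tfrac{\mathsf s}4+\tfrac{\mathsf c^2}{24}\big)\ge\tfrac\delta{24}.
\end{equation*}
In both cases the right hand side of \eqref{eq_inner1} is at most $1-\frac{\delta}{24}+C\beta\delta$, which is less than $1$ for small $\beta$.
\end{proof}

\begin{proposition}[a priori estimates]\label{prop_apriori}
Every $w\in\cA$ satisfies
\begin{gather}
|w(x,y)-w(x',y)|\le|x-x'|,\label{eq_lip}\\
-C\le w(x,y)-w(x,0)\le nG(y)+C,\label{eq_vert}\\
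\max_{|x|=r}w(x,0)\ge w(0)+r-C\log r\qquad\textrm{for }r\ge2.\label{eq_growth}
\end{gather}
\end{proposition}

\begin{proof}
If $(p,q)\in\R^n\times\R$ is a subgradient of $w$ at some point, then $w-p\cdot x$ is bounded below on $\Sigma$. Thus $|p|\le1$ by Lemma \ref{lem_outer} (outer barriers), which gives \eqref{eq_lip}.

To prove \eqref{eq_vert}, by translation it suffices to show that if $\min_yw(0,y)=0$, then $w(0,y)\le nG(y)+C$. For $|x|<-t$ we have $\min_yw(x,y)<-t$ by \eqref{eq_lip}. Hence, over this region the upper sheet of $M_t$ is a smooth graph $y=\frac\pi2-v(x,t)$, where $0<v<\pi$. Since $v$ is convex in $x$, we have
\begin{equation*}
v_t=\Delta_xv-\frac{\nabla^2v(\nabla v,\nabla v)}{1+|\nabla v|^2}\le\Delta_xv .
\end{equation*}
For $\tau>0$, convexity also yields
\begin{equation*}
v(x,-\tau)\le v(0,-\tau)+\pi|x|/\tau\le v(0,-\tau)+\pi\tau^{-1/2}+\pi\tau^{-3/2}|x|^2 .
\end{equation*}
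Consider the solution of the heat equation
\begin{equation*}
2\pi e^{t/n}\sum_{i=1}^n\cosh\frac{x_i}{\sqrt n}+v(0,-\tau)+\pi\tau^{-1/2}+\pi\tau^{-3/2}\big(|x|^2+2n(t+\tau)\big).
\end{equation*}
Its first term is at least $\pi$ on $\{|x|=-t\}$, because $\max_i|x_i|\ge|x|/\sqrt n$. By the maximum principle it thus lies above $v$ for $-\tau\le t<0$. Since the flow sweeps out $\Sigma$, we have $v(0,-\tau)\to0$ as $\tau\to\infty$, and we infer that $v(0,t)\le2\pi ne^{t/n}$. The same argument applies to the lower sheet. Hence
\begin{equation*}
\cos y\le\tfrac\pi2-|y|\le2\pi n\,e^{-w(0,y)/n},
\end{equation*}
which proves \eqref{eq_vert}.

To prove \eqref{eq_growth}, we apply Lemma \ref{lem_inner} (inner barriers) to the uniform probability measure $\alpha$. Then $\psi(0)=0$ and $\psi(x)\ge|x|-C\log(2+|x|)$. Set $\lambda=1-1/r$. The function $W(X)=\lambda^2W^\alpha(X/\lambda)$ is a strict supersolution in $\lambda\Sigma$ that tends to infinity as $|y|\to\lambda\frac\pi2$. So the maximum of $w-W$ over $\lambda\Sigma\cap\{|x|\le r\}$ is attained at a point $(x,y)$ with $|x|=r$. Using \eqref{eq_vert}, we conclude that
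\begin{align*}
w(0)-\tfrac1{24}\le (w-W)(x,y)&\le w(x,0)+nG(\lambda\tfrac\pi2)+C-\lambda^2\psi(x/\lambda)\\
&\le w(x,0)-r+C\log r.\qedhere
\end{align*}
\end{proof}

\begin{proposition}[compactness]\label{prop_compact}
The space $\cA_0$ is compact. Moreover,
\begin{equation}\label{eq_uniform}
w(x,y)-w(x,0)\to\infty\quad\textrm{as }|y|\to\tfrac\pi2,
\end{equation}
uniformly in $x\in\R^n$ and $w\in\cA$.
\end{proposition}

\begin{proof}
By \eqref{eq_lip}, \eqref{eq_vert}, convexity and (V1), any sequence $w_j\in\cA_0$ has a subsequence that converges to a convex solution $w$ on $\Sigma$. By (V3), a convex function of $y$ alone is not a solution. So there is a point where $w$ is differentiable with $p=\nabla w\ne0$. Subgradients of $w_j$ at this point converge to the gradient of $w$. Hence $w_j\ge p_j\cdot x+c$, where $p_j\to p$ and $c$ is independent of $j$. Passing to the limit in \eqref{eq_outer} with $\lambda=|p|/2$, we see that $w\in\cA_0$.

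If \eqref{eq_uniform} failed, then after translating and reflecting we would find $w_j\in\cA_0$ and $y_j\to\frac\pi2$ such that $w_j(0,y_j)$ is bounded above. By convexity, any limit of the $w_j$ would be bounded above on $\{0\}\times[0,\frac\pi2)$. This contradicts the first part.
\end{proof}

By \eqref{eq_uniform} we can fix $y_*=y_*(n)\in(0,\frac\pi2)$ such that $w(x,y)>w(x,0)$ for $|y|\ge y_*$. Then, for every $w\in\cA$,
\begin{equation}\label{eq_ystar}
Z(w)\subset\{|y|<y_*\},\qquad\textrm{and}\qquad y\,w_y>0\ \textrm{ for }|y|\ge y_*.
\end{equation}

\bigskip

\section{Setting up the fine analysis of the edge}\label{sec_setup}

Throughout this section, $w\in\cA_0$. We use polar coordinates $x=r\omega$, and write $Dw=(p,q)\in\R^n\times\R$. We set
\begin{equation}
E(x):=|x|-w(x,0).
\end{equation}
By \eqref{eq_lip}, we have $0\le E\le 2r$, and $E$ is nondecreasing along rays from the origin. By \eqref{eq_growth} and \eqref{eq_lip}, for $r\ge 2$ we have $E(r\omega)\le C\log r$ for all $\omega$ in some spherical cap of radius $1/r$. Hence, there is a constant $C_0=C_0(n)$ such that the total mass $m(r)$ of $\mu_r=\mu_r(w)$ satisfies
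\begin{equation}\label{eq_mass}
m(r)\ge r^{-C_0}\qquad\textrm{and}\qquad m(r')\le(r'/r)^{\frac{n-1}2}m(r)\qquad\textrm{for }r'\ge r\ge2 .
\end{equation}

\begin{lemma}[gradient estimate]\label{lem_grad}
If $(p,q)$ is a subgradient of $w$ at $(r\omega,y)$, where $r>0$, then
\begin{equation}
\tfrac12|p-\omega|^2\le1-p\cdot\omega\le\frac{E(r\omega)+C+n\min\{G(y),\log(1+|q|)\}}{r}.
\end{equation}
\end{lemma}

\begin{proof}
The first inequality holds since $|p|\le1$. For any $|y'|<\frac\pi2$ we have $w(0,y')\ge w(r\omega,y)-r\,p\cdot\omega+q(y'-y)$. Together with \eqref{eq_vert} this gives
\begin{equation*}
r(1-p\cdot\omega)\le E(r\omega)+C+nG(y')+|q||y'-y|.
\end{equation*}
The choice $y'=y$ gives the bound with $G(y)$. For the other bound, let $y'$ be the point closest to $y$ that satisfies $\frac\pi2-|y'|\ge(1+|q|)^{-1}$. Then $|q||y'-y|\le1$ and $G(y')\le\log(1+|q|)+C$.
\end{proof}

Wherever $w$ is smooth and $p\neq0$, we define
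\begin{equation}
\rho:=|p|,\qquad e:=\frac p\rho,\qquad\theta:=\arctan\frac q\rho,\qquad\zeta:=\log\frac{\cos y}{\cos\theta}.
\end{equation}
Note that a grim hyperplane has $\rho=1$, $\theta=y$ and $\zeta=0$.

\begin{lemma}[angle equation]\label{lem_angle}
At such points we have
\begin{equation}\label{eq_angle}
\theta_y-1=\frac1\rho-1-\Div e+e\cdot\nabla\zeta ,
\end{equation}
as well as
\begin{equation}\label{eq_angle_est}
0\le\Div e\le\frac{\Delta_xw}\rho\qquad\textrm{and}\qquad|\theta_y-1|\le\frac{1-\rho+2\sqrt{\Delta_xw}}{\rho}.
\end{equation}
\end{lemma}

\begin{proof}
Equation \eqref{eq_level} says that the vector field $Dw/|Dw|=(e\cos\theta,\sin\theta)$ has divergence $1/|Dw|=\rho^{-1}\cos\theta$. Dividing by $\cos\theta$ gives
\begin{equation*}
\Div e-\tan\theta\;e\cdot\nabla\theta+\theta_y=1/\rho.
\end{equation*}
Since $\nabla\zeta=\tan\theta\,\nabla\theta$, this is \eqref{eq_angle}.

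Next, $\rho\Div e$ is the trace of $\nabla^2w$ over $e^\perp\subset\R^n$. In terms of the unit vector $f=(-e\sin\theta,\cos\theta)$, equation \eqref{eq_level} reads $\rho\Div e+D^2w(f,f)=1$. By convexity it follows that $D^2w(f,f)\le1$ and
\begin{equation*}
0\le\rho\Div e\le\min\{1,\Delta_xw\}\le\sqrt{\Delta_xw}.
\end{equation*}
Finally, $e\cdot\nabla\theta=D^2w(f,(e,0))/|Dw|$, so the Cauchy-Schwarz inequality for $D^2w$ yields
\begin{equation*}
\rho\,|e\cdot\nabla\zeta|=|\sin\theta|\,|D^2w(f,(e,0))|\le\sqrt{\Delta_xw}.
\end{equation*}
This implies \eqref{eq_angle_est}.
\end{proof}

We now fix a scale $R\ge R_0$, where $R_0=R_0(n)$ is sufficiently large. We write $f\lesssim g$ or $f=O^*(g)$ if $|f|\le C(\log R)^Cg$. We set
\begin{equation}
s:=R^{-1/18},\quad B:=C_0+n+3,\quad y_R:=\tfrac\pi2-R^{-2},\quad I:=[-y_R,y_R],
\end{equation}
and denote by $\av{\cdot}$ the average over $y\in I$. The function
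\begin{equation}
\phi:=\av{w-G}
\end{equation}
is $1$-Lipschitz on $\R^n$. Since $G$ is integrable, \eqref{eq_vert} gives $|\phi-w(\cdot,0)|\le C$. Our analysis takes place in the region
\begin{equation}
\Omega:=\{x\in\R^n\,:\,R\le|x|\le2R,\ |x|-\phi(x)\le2B\log R\}.
\end{equation}
If $\operatorname{dist}(x,\Omega)\le2$, then $E(x)\le C\log R$. For such $x$, Lemma \ref{lem_grad} (gradient estimate) yields
\begin{equation}\label{eq_grad}
0\le1-\rho\le1-p\cdot\omega\lesssim R^{-1}\qquad\textrm{and}\qquad|p-\omega|\lesssim R^{-1/2},
\end{equation}
provided that $y\in I$ or $|q|\le R^2$. In particular, such points $(x,y)$ lie outside $Z(w)$. So $w$ is smooth there, and $\rho\ge\frac12$.

\begin{proposition}[grim profile]\label{prop_profile}
Set $\eps(y):=s$ for $|y|\le\frac\pi2-s$, and $\eps(y):=1$ otherwise. Then, on $\Omega\times I$ we have
\begin{equation}\label{eq_profile}
|w(x,y)-w(x,0)-G(y)|+|\zeta(x,y)|\lesssim\eps(y).
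\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq_vert} and convexity we have $|q|\le CR^2\log R$ on $\Omega\times I$. Since $\zeta=\frac12\log(1+q^2/\rho^2)-G$, the left hand side of \eqref{eq_profile} is at most $C\log R$. It remains to treat $|y|\le\frac\pi2-s$.

Fix $x_0=r_0\omega_0\in\Omega$. By \eqref{eq_grad} we have $|p-\omega_0|\le R^{-1/3}=s^6$ on $\overline B_1(x_0)\times I$. The divergence theorem thus gives $\int_{B_1(x_0)}\Delta_xw\,dx\le Cs^6$ for every $y\in I$. By \eqref{eq_angle_est} and the Cauchy-Schwarz inequality, there is a point $x'\in B_1(x_0)$ with
\begin{equation*}
\int_I|\theta_y(x',y)-1|\,dy\le Cs^3 .
\end{equation*}
Since $|\theta|<\frac\pi2$, the function $\theta-y$ is at most $R^{-2}$ at $y_R$ and at least $-R^{-2}$ at $-y_R$. Hence $|\theta(x',y)-y|\le Cs^3$ on $I$. For $|y|\le\frac\pi2-\frac s2$, using $q=\rho\tan\theta$, we infer that $|q(x',y)-\tan y|\le Cs^3/\cos^2y$. We integrate this in $y$, and use that $w(x_0,y)-w(x',y)=\omega_0\cdot(x_0-x')+O(s^6)$, to obtain
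\begin{equation*}
|w(x_0,y)-w(x_0,0)-G(y)|\le Cs^2\qquad\textrm{for }|y|\le\tfrac\pi2-\tfrac s2.
\end{equation*}
Now let $|y|\le\frac\pi2-s$. By convexity, $q(x_0,y)$ lies between the two difference quotients of $w(x_0,\cdot)$ at $y$ with step size $d=s\cos y$. Thus
\begin{equation*}
|q(x_0,y)-\tan y|\le\frac{Cs^2}d+\frac{Cd}{\cos^2y}\le\frac{Cs}{\cos y}.
\end{equation*}
It follows that $e^{2\zeta}=\cos^2y+\rho^{-2}(q\cos y)^2=1+O(s)$ at $(x_0,y)$, which proves the proposition.
\end{proof}

Since $\av\eps\le Cs$, the proposition also yields
\begin{equation}\label{eq_phi}
|\phi-w(\cdot,0)|\lesssim s\quad\textrm{on }\Omega,\qquad\textrm{and}\qquad|w-G-\phi|\lesssim\eps\quad\textrm{on }\Omega\times I.
\end{equation}

\bigskip

\section{The asymptotic measure}\label{sec_measure}

In this section, we test the angle equation against a truncation of the density of $\mu_r$. We keep the notation of Section \ref{sec_setup}, and abbreviate $m=m(R)$ and $\bar p=\av p=\nabla\phi$. We fix $R'\in(R,2R]$ and a function $\eta=\eta(\omega)$ with $\|\eta\|_{C^1(S^{n-1})}\le1$. We set
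\begin{equation}
A:=\{R\le|x|\le R'\},\qquad [f]:=\int_{|x|=R'}f-\int_{|x|=R}f .
\end{equation}
On the annulus $A$ we consider the weight
\begin{equation}
\Psi:=r^{-\frac{n-1}2}\max\big\{e^{(\phi-r)/2}-R^{-B},0\big\}.
\end{equation}
It is Lipschitz and vanishes outside $\Omega$. So all integrands below are supported in $\Omega$, and we may integrate by parts. Almost everywhere in $A\cap\Omega$ we have
\begin{equation}\label{eq_dPsi}
\nabla\Psi=\Psi V+O(R^{-B}),\qquad\textrm{where}\quad V:=\frac{\bar p-\omega}{2}-\frac{n-1}{2r}\,\omega .
\end{equation}
By \eqref{eq_mass} and the choice of $B$, the integral of a term of size $O^*(R^{-B})$ over $A$, or over a sphere in $A$, is $O^*(R^{-3}m)$. Such terms will be absorbed without further comment. Outside $\Omega$ we have $e^{-E/2}\le CR^{-B}$. Hence, \eqref{eq_phi} and \eqref{eq_mass} give
\begin{equation}\label{eq_Psi_mu}
\int_{|x|=r}\eta\Psi=(4\pi)^{\frac{n-1}2}\int\eta\,d\mu_r+O^*(sm)\qquad\textrm{for }R\le r\le R'.
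\end{equation}
In particular,
\begin{equation}\label{eq_Psi_mass}
\int_{|x|=r}\Psi\le Cm\qquad\textrm{and}\qquad\int_A\Psi\le CRm .
\end{equation}

We decompose $p=a\omega+b$ and $\bar p=\bar a\omega+\bar b$, where $b,\bar b\perp\omega$. By \eqref{eq_grad}, on $\Omega\times I$ the quantities $1-a$, $1-\bar a$, $|b|^2$ and $|\bar b|^2$ are all $O^*(R^{-1})$. This implies
\begin{align}
\frac1\rho-1&=1-a-\frac{|b|^2}2+O^*(R^{-2}),\label{eq_exp1}\\
e\cdot V&=\frac{\bar a-1+b\cdot\bar b}{2}-\frac{n-1}{2r}+O^*(R^{-2}).\label{eq_exp2}
\end{align}
Using also that $\nabla\eta\perp\omega$ and $|\nabla\eta|\le R^{-1}$, we get
\begin{equation}\label{eq_sizes}
|V|\lesssim R^{-1/2},\qquad|e\cdot V|\lesssim R^{-1},\qquad|e\cdot\nabla\eta|\lesssim R^{-3/2}.
\end{equation}

\begin{lemma}[error estimates]\label{lem_errors}
We have
\begin{align}
\int_A\Psi\av{|p-\bar p|^2}&\lesssim sm,\label{eq_err1}\\
\Big|\int_A\eta\Psi\av{e\cdot\nabla\zeta}\Big|&\lesssim sm,\label{eq_err2}\\
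\int_A\Psi\,|\av{\theta_y-1}|&\lesssim R^{-1}m.\label{eq_err3}
\end{align}
\end{lemma}

\begin{proof}
Fix $y\in I$. We write $\Delta_xw=\Div(p-\omega)+\frac{n-1}r$ and integrate by parts. By \eqref{eq_grad}, \eqref{eq_Psi_mass} and \eqref{eq_sizes} this gives
\begin{equation}\label{eq_lap}
\int_A\Psi\Delta_xw=[\Psi(a-1)]-\int_A(p-\omega)\cdot\nabla\Psi+\int_A\frac{n-1}r\Psi\lesssim m .
\end{equation}
Let $h=w-G-\phi$. Then $\nabla h=p-\bar p=O^*(R^{-1/2})$, and $|h|\lesssim\eps(y)$ by \eqref{eq_phi}. Moreover, $|\Delta_xh|\le\Delta_xw+\av{\Delta_xw}$ by convexity. Using \eqref{eq_lap}, we obtain
\begin{equation*}
\int_A\Psi|\nabla h|^2=[\Psi h\,\omega\cdot\nabla h]-\int_Ah\,\big(\Psi\Delta_xh+\nabla\Psi\cdot\nabla h\big)\lesssim\eps(y)\,m .
\end{equation*}
Similarly, using \eqref{eq_profile}, \eqref{eq_sizes}, \eqref{eq_lap} and $0\le\Div e\le2\Delta_xw$, we obtain
\begin{equation*}
\int_A\eta\Psi\,e\cdot\nabla\zeta=[\eta\Psi\zeta\,e\cdot\omega]-\int_A\zeta\,\big(e\cdot\nabla(\eta\Psi)+\eta\Psi\Div e\big)=O^*(\eps(y)\,m).
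\end{equation*}
Averaging over $y\in I$ gives \eqref{eq_err1} and \eqref{eq_err2}.

To prove \eqref{eq_err3}, observe first that for $x\in\Omega$ we have
\begin{equation*}
|\av{\theta_y-1}|\le2R^{-2}+\big(\tfrac\pi2-\theta(x,y_R)\big)+\big(\tfrac\pi2+\theta(x,-y_R)\big).
\end{equation*}
We estimate the first bracket; the second one is handled in the same way. For $y\ge y_R$, the function $w$ is smooth and $q>0$ by \eqref{eq_ystar}. Also, $q\to\infty$ as $y\to\frac\pi2$. Let $y'$ be the smallest $y\ge y_R$ with $q(x,y)\ge R^2$. By \eqref{eq_grad} we have $\rho\ge\frac12$ on $[y_R,y']$. Since $\frac\pi2-\theta(x,y')\le R^{-2}$, it follows from \eqref{eq_angle_est} that
\begin{equation}\label{eq_tail}
\tfrac\pi2-\theta(x,y_R)\le R^{-2}+C\int_{y_R}^{\pi/2}(1+\Delta_xw)\,dy .
\end{equation}
For every $y\ge y_R$, using only $|p|\le1$, we have
\begin{equation*}
\int_A\Psi\Delta_xw=[\Psi\,p\cdot\omega]-\int_Ap\cdot\nabla\Psi\le CRm .
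\end{equation*}
The interval of integration in \eqref{eq_tail} has length $R^{-2}$. Hence, integrating \eqref{eq_tail} against $\Psi$ yields \eqref{eq_err3}.
\end{proof}

\begin{proposition}[approximate conservation law]\label{prop_conservation}
We have
\begin{equation}\label{eq_conservation}
\Big|\int\eta\,d\mu_{R'}-\int\eta\,d\mu_R\Big|\le CR^{-1/20}\,m(R).
\end{equation}
\end{proposition}

\begin{proof}
We multiply \eqref{eq_angle} by $\eta\Psi$, average over $I$ and integrate over $A$. By \eqref{eq_err2} and \eqref{eq_err3}, this gives
\begin{equation*}
\int_A\eta\Psi\,\av{\rho^{-1}-1-\Div e}=O^*(sm).
\end{equation*}
We integrate the last term by parts. Using $e\cdot\omega=1+O^*(R^{-1})$, \eqref{eq_dPsi} and \eqref{eq_sizes}, we get
\begin{equation}\label{eq_main1}
\int_A\eta\Psi\,\av{\rho^{-1}-1+e\cdot V}-[\eta\Psi]=O^*(sm).
\end{equation}
Now comes the decisive cancellation. When we add \eqref{eq_exp1} and \eqref{eq_exp2} and average, the terms that are quadratic in $b$ combine to a variance:
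\begin{equation*}
\av{\rho^{-1}-1+e\cdot V}=\frac{1-\bar a}2-\frac{n-1}{2r}-\frac12\av{|b-\bar b|^2}+O^*(R^{-2}).
\end{equation*}
By \eqref{eq_err1} and \eqref{eq_Psi_mass}, the last two terms contribute $O^*(sm)$ to \eqref{eq_main1}. The first two terms give a divergence, since by \eqref{eq_dPsi} we have
\begin{equation*}
\eta\Psi\Big(\frac{1-\bar a}2-\frac{n-1}{2r}\Big)=-\Div(\eta\Psi\omega)+O(R^{-B}).
\end{equation*}
Thus, \eqref{eq_main1} becomes $-2[\eta\Psi]=O^*(sm)$. In view of \eqref{eq_Psi_mu} and $s=R^{-1/18}$, this proves the proposition.
\end{proof}

\begin{theorem}[asymptotic measure]\label{thm_measure}
For every $w\in\cA$ the limit $\mu(w)=\lim_{r\to\infty}\mu_r(w)$ exists in $\mathfrak M$. The map $\mu:\cA\to\mathfrak M$ is continuous, and statements (b) and (c) of Theorem \ref{thm_class} hold.
\end{theorem}

\begin{proof}
Since $\mu_r(w+c)=e^{c/2}\mu_r(w)$, it suffices to consider $w\in\cA_0$. We enlarge $R_0$ so that the factor $CR^{-1/20}$ in \eqref{eq_conservation} is at most $\frac12$. Since $0\le E\le2r$, we have $C^{-1}\le m(R_0)\le C$. Applying \eqref{eq_conservation} with $\eta=1$ at the scales $2^jR_0$, we see that $C^{-1}\le m(r)\le C$ for all $r\ge R_0$. Summing \eqref{eq_conservation} over dyadic scales, we then infer that $\mu_r$ converges weakly to a measure $\mu=\mu(w)$ with
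\begin{equation}\label{eq_rate}
C^{-1}\le\mu(S^{n-1})\le C,\qquad\Big|\int\eta\,d\mu_r-\int\eta\,d\mu\Big|\le Cr^{-1/20}\|\eta\|_{C^1}
\end{equation}
for all $r\ge R_0$ and $\eta\in C^1(S^{n-1})$. For fixed $r$ the map $w\mapsto\mu_r(w)$ is continuous, and \eqref{eq_rate} is uniform in $w\in\cA_0$. Hence, the map $w\mapsto \mu(w)$ is continuous.

To prove (b), fix $\xi\in\R^n$. The measure $\mu_r(w(\cdot+\xi,\cdot))$ is obtained from $\mu_r(w)$ by multiplying with the factor
\begin{equation*}
\exp\tfrac12\big(w(r\omega+\xi,0)-w(r\omega,0)\big)\le e^{|\xi|/2}.
\end{equation*}
On the set $\{\omega:E(r\omega)\le n\log r\}$, Lemma \ref{lem_grad} (gradient estimate) shows that this factor equals $e^{\xi\cdot\omega/2}+o(1)$, uniformly as $r\to\infty$. The complement has $\mu_r$-measure at most $Cr^{-1/2}$. This proves (b).

Finally, the function $w(\cdot+\xi,\cdot)-w(\xi,0)$ belongs to $\cA_0$. By (b), its asymptotic measure has total mass $e^{-w(\xi,0)/2}\int e^{\xi\cdot z/2}\,d\mu(z)$. By \eqref{eq_rate} this number lies between $C^{-1}$ and $C$, which is (c).
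\end{proof}

\bigskip

\section{A comparison principle}\label{sec_comparison}

In this section, we show that the asymptotic measure determines the flow. We first deal with the region near $\partial\Sigma$. Recall the constant $y_*$ from \eqref{eq_ystar}.

\begin{lemma}[comparison near the boundary]\label{lem_tails}
If $w_1,w_2\in\cA$ satisfy $w_1\le w_2$ on $\{|y|\le y_*\}$, then $w_1\le w_2$ on $\Sigma$.
\end{lemma}

\begin{proof}
For $0<\sigma<\frac\pi2-y_*$, consider the function
\begin{equation*}
f(x,y):=w_1(x,y)-w_2(x,y+\sigma)\qquad\textrm{on }\{y_*\le y<\tfrac\pi2-\sigma\}.
\end{equation*}
It suffices to show that $f\le0$, since we can then let $\sigma\to0$ and argue in the same way for $y<0$. By \eqref{eq_ystar} we have $f\le0$ on $\{y=y_*\}$. By \eqref{eq_vert}, \eqref{eq_uniform} and $w_1(\cdot,0)\le w_2(\cdot,0)$, the function $f$ is bounded above and tends to $-\infty$ as $y\to\frac\pi2-\sigma$, uniformly in $x$.

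Suppose that $c:=\sup f>0$, and let $(x_j,y_j)$ be a maximizing sequence. By \eqref{eq_vert}, the numbers $w_1(x_j,0)-w_2(x_j,0)$ are bounded. Using Proposition \ref{prop_compact} (compactness), we replace $w_i$ by a subsequential limit of $w_i(\cdot+x_j,\cdot)-w_2(x_j,0)$. Then $f$ attains its maximum $c$ at a point $(0,y')$ with $y_*<y'<\frac\pi2-\sigma$. We choose $y'$ as large as possible.

By \eqref{eq_ystar}, near $(0,y')$ the level sets of $w_1$ and of $w_2(\cdot,\cdot+\sigma)+c$ are smooth graphical mean curvature flows. They are ordered, and they touch at $(0,y')$. By the strong maximum principle they agree near this point at slightly earlier times. This means that $f(0,y)=c$ for some $y>y'$, which contradicts the choice of $y'$.
\end{proof}

\begin{theorem}[comparison principle]\label{thm_comparison}
If $w_1,w_2\in\cA$ and $\mu(w_1)\le\mu(w_2)$, then $w_1\le w_2$.
\end{theorem}

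\begin{proof}
By \eqref{eq_formula} and \eqref{eq_vert}, the number $c:=\sup_{|y|\le y_*}(w_1-w_2)$ is finite. By Lemma \ref{lem_tails} we have $w_1\le w_2+c$ on $\Sigma$. Suppose that $c>0$.

Let us call $(u_1,u_2)\in\cA\times\cA$ a \emph{touching pair} if $u_1\le u_2$ with equality at some point, and if
\begin{equation}\label{eq_pair}
\mu(u_1)\le e^{-c/2}\mu(u_2).
\end{equation}
By Theorem \ref{thm_measure} (asymptotic measure), condition \eqref{eq_pair} is preserved when we translate both functions by the same vector in $\R^n$, add the same constant to both, or pass to a limit. It holds for $(w_1,w_2+c)$. Translating this pair along a maximizing sequence in $\{|y|\le y_*\}$, and passing to a limit as in the previous proof, we thus obtain a touching pair.

\begin{claim}[regular contact point]\label{claim_contact}
There is a touching pair with $u_1(X)=u_2(X)$ at some point $X\notin Z(u_2)$.
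\end{claim}

\begin{proof}[Proof of Claim \ref{claim_contact}]
Choose a touching pair for which the space $L\subset\R^n\times\{0\}$ of directions in which $u_2$ is constant has the largest possible dimension. The convex function $u_1$ is bounded above on all lines parallel to $L$, so it is constant on them as well. Hence, both functions restrict to solutions of \eqref{eq_level} in $\Sigma\cap L^\perp$. Suppose that the nonempty set $\mathcal C:=\{u_1=u_2\}\cap L^\perp$ is contained in $Z(u_2)$. By \eqref{eq_ystar}, both $\mathcal C$ and $Z(u_2)$ are then closed subsets of $\{|y|\le y_*\}$.

If $\mathcal C$ were bounded, then applying (V2) in a small neighborhood of $\mathcal C$ in $L^\perp$ would give a contradiction. So there are points $X_j=(x_j,y_j)\in\mathcal C$ with $|x_j|\to\infty$, such that $X_j/|X_j|$ converges to a horizontal unit vector $\xi\perp L$. Since $u_1(X_j)=u_2(X_j)=\min u_2$, a subsequence of the translates $u_i(\cdot+x_j,\cdot)$ converges to a touching pair $(\hat u_1,\hat u_2)$. The closed convex set $Z(u_2)$ contains the segment from $X_j$ to $X_1$, and also the ray from $X_j$ in direction $\xi$. Hence, $Z(\hat u_2)$ contains a line in direction $\xi$. By convexity, $\hat u_2$ is constant in all directions of $L\oplus\R\xi$. This contradicts the maximality of $\dim L$.
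\end{proof}

Take a pair and a point as in the claim, and set $t_0=-u_2(X)$. Since $-t_0>\inf u_2\ge\inf u_1$, both flows $M^i_t=\{u_i=-t\}$ are smooth for $t\le t_0$. Their time slices are connected, because they bound convex sets that are not slabs. The first flow encloses the second one, and they touch at time $t_0$. By the strong maximum principle, $M^1_t=M^2_t$ for all $t\le t_0$. In other words,
\begin{equation*}
\max\{u_1,-t_0\}=\max\{u_2,-t_0\}.
\end{equation*}
Thus, the densities of $\mu_r(u_1)$ and $\mu_r(u_2)$ differ by at most $r^{\frac{n-1}2}e^{-(r+t_0)/2}$. It follows that $\mu(u_1)=\mu(u_2)$. Since this measure is nonzero, this contradicts \eqref{eq_pair}. Hence $c\le0$, and the theorem is proved.
\end{proof}

\bigskip

\section{Conclusion of the proof}\label{sec_conclusion}

It remains to show that every measure occurs. We start with flows that emerge from bounded polytopes, with prescribed positions of the facets.

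\begin{proposition}[finitely supported measures]\label{prop_existence}
Let $z_1,\dots,z_N\in S^{n-1}$ be distinct points whose convex hull contains the origin in its interior, and let $a_1,\dots,a_N>0$. Then there exists $w\in\cA$ with $\mu(w)=\sum_ia_i\delta_{z_i}$.
\end{proposition}

\begin{proof}
Set $\ell_i(x):=x\cdot z_i+2\log a_i$ and $\underline W:=\max_i\ell_i+G$. Let $\overline W:=W^\alpha$ be the strict supersolution from Lemma \ref{lem_inner} (inner barriers) for $\alpha=\sum_ia_i^{2\beta}\delta_{z_i}$. Then $\psi=\beta^{-1}\log\sum_ie^{\beta\ell_i}$, so $\overline W-\underline W$ is nonnegative and bounded.

The sublevel sets of $\underline W$ are compact and convex. For large $j$ we choose a smooth compact uniformly convex body $D_j$ with
\begin{equation*}
\{\underline W\le j\}\subset D_j\subset\{\underline W\le j+\tfrac1j\}.
\end{equation*}
Let $\tau_j$ be its arrival time from (V4), and set $w_j:=j-\tau_j$. We claim that
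\begin{equation*}
\underline W-\tfrac1j\le w_j\le\overline W\qquad\textrm{in }D_j.
\end{equation*}
Indeed, both inequalities hold on $\partial D_j$. The first one extends to $D_j$ by (V2), applied to each of the solutions $\ell_i+G$, and the second one extends since $\overline W$ is a strict supersolution. By (V4) the functions
\begin{equation*}
2j-2\sqrt{j\tau_j}=2j\big(1-\sqrt{1-w_j/j}\,\big)
\end{equation*}
are convex. On compact subsets of $\Sigma$ they differ from $w_j$ by $O(1/j)$. Hence, a subsequence of the $w_j$ converges locally uniformly to a convex solution $w$ with $\underline W\le w\le\overline W$. In particular, $w\in\cA$.

To compute $\mu(w)$, choose small disjoint neighborhoods $U_i\subset S^{n-1}$ of the points $z_i$. Outside their union, the density of $\mu_r(w)$ tends to zero exponentially as $r\to\infty$. For $\omega\in U_i$, the differences $(\ell_i-\ell_k)(r\omega)$, where $k\neq i$, tend to infinity uniformly. So $\psi-\ell_i$ and $1-|\nabla\psi|^2$ tend to zero at $r\omega$, and $w(r\omega,0)=\ell_i(r\omega)+o(1)$. Thus, on $U_i$ the density of $\mu_r(w)$ is
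\begin{equation*}
(1+o(1))\,a_i\Big(\frac r{4\pi}\Big)^{\frac{n-1}2}e^{-r|\omega-z_i|^2/4}.
\end{equation*}
This converges weakly to $a_i\delta_{z_i}$, which proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_class}]
By Lemma \ref{lem_arrival} (arrival times), the flows in question are the elements of $\cA$. By Theorem \ref{thm_measure} (asymptotic measure), the map $\mu:\cA\to\mathfrak M$ is well defined and continuous, and satisfies (b) and (c). One implication in (a) is clear from \eqref{def_mur}, and the other one is Theorem \ref{thm_comparison} (comparison principle). In particular, the map is injective.

Suppose now that $w_j\in\cA$ and $\mu(w_j)\to\mu_\infty\in\mathfrak M$. By \eqref{eq_formula} with $x=0$, the sequence $w_j(0)$ is bounded. Hence, by Proposition \ref{prop_compact} (compactness), every subsequence has a further subsequence converging to some $w\in\cA$, and by continuity $\mu(w)=\mu_\infty$. Since both spaces are metrizable, this shows that the image of the map is closed in $\mathfrak M$ and, by injectivity, that the inverse map is continuous.

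Finally, the measures from Proposition \ref{prop_existence} are dense in $\mathfrak M$. Indeed, any measure can be approximated by finitely supported ones, to which we can add small atoms at $\pm e_1,\dots,\pm e_n$. Hence, the map is surjective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_blowdown}]
The blowdown of a nonempty closed convex set is its recession cone. For a nonempty sublevel set of $w\in\cA$, this cone consists of the vectors $(\xi,0)$ such that $w(\lambda\xi,0)$ is bounded above for $\lambda\ge0$. By \eqref{eq_formula}, this holds if and only if $\xi\cdot z\le0$ for all $z\in\spt\mu$. This proves \eqref{eq_polar}.

A convex flow splits off a line if and only if its blowdown contains one. In the collapsed case the blowdown has dimension at most $n$ by \eqref{eq_polar}. In the noncollapsed case it lies in the axis of the tangent flow at $-\infty$, and thus has dimension at most $n-1$, see \cite[Section 2]{DH}.

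Conversely, let $\Gamma$ be a closed convex cone of dimension at most $n$ that contains no line. After a rotation, $\Gamma\subset\R^n\times\{0\}$. Its polar cone $\Gamma^\circ\subset\R^n$ has nonempty interior, so we can choose $\mu\in\mathfrak M$ with $\spt\mu=\Gamma^\circ\cap S^{n-1}$. By Theorem \ref{thm_class} and \eqref{eq_polar}, the flow $M^\mu_t$ exists and has blowdown $\Gamma^{\circ\circ}=\Gamma$. In particular, it does not split off a line.
\end{proof}

\bigskip

\end{document}
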